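# Random relabelling makes matrices strongly free: the spectrum of a random twist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deterministic matrices become strongly asymptotically free when conjugated by independent uniform permutations. The main hypothesis is that polynomials in the matrices have almost constant diagonal outside $O(N^\alpha)$ positions, for some $\alpha<1/2$. The exponent $1/2$ is sharp. This is a common generalization of the strong convergence theorems of Bordenave–Collins and Collins–Male, in their in-probability form. It gives a Friedman theorem for random twists of arbitrary bounded-degree vertex-transitive graphs, and shows that random twisted hypercubes contain spanning almost-Ramanujan graphs. We also determine the order of their mixing time.

## 1. Introduction

Benjamini, Dikstein, Gross and Zhukovskii (arXiv:2211.06988, below BDGZ) study the *twist* $G^0\star_\sigma G^1$, in which two graphs are joined by a uniformly random perfect matching. Iterating it gives the random twisted hypercube. Their underlying question is how random a structured graph becomes when it is twisted. We answer this for the spectrum.

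### Previous results

- BDGZ proved a semicircle law and vertex expansion for twisted hypercubes. Aragão, Collares, Dahia and Marciano then settled the asymptotic diameter.
- Hermon, Sly and Sousi (Ann. Probab. 2022) proved cutoff for general bounded-degree graphs with an added random matching.
- Friedman (Mem. AMS 2008) proved that random regular graphs are almost Ramanujan. Bordenave and Collins (Ann. Math. 2019) proved strong convergence for independent uniform permutations. Chen, Garza-Vargas, Tropp and van Handel gave another proof, and Huang, McKenzie and Yau proved edge universality for regular graphs. These results do not allow a prescribed graph on the same $N$ vertices.
- Male (2012) and Collins and Male (Ann. Sci. ENS 2014) allow deterministic matrices, but need Gaussian or Haar unitary randomness.
- For randomly permuted deterministic matrices, Au, Cébron, Dahlqvist, Gabriel and Male (Ann. Probab. 2021) proved freeness over the diagonal, which does not control extreme eigenvalues. Marcus, Spielman and Srivastava (*Interlacing families IV*) obtain a one-sided bound for sums, for *some* choice of permutations.

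To my knowledge, no general strong convergence theorem was known for randomly permuted deterministic matrices.

### The main theorem

Write "whp" for "with probability tending to 1", and $\operatorname{tr}$ for the normalized trace. A *family* $\mathbf A$ is a sequence, indexed by $N$, of tuples of $N\times N$ matrices. The tuples have fixed length and uniformly bounded norms.

Call $\mathbf A$ **homogeneous** if there is $\alpha<1/2$ such that, for every $*$-polynomial $p$ and every $\delta>0$,
$$\#\{x:\ |p(\mathbf A)_{xx}-\operatorname{tr}p(\mathbf A)|>\delta\}=O(N^\alpha).$$
Examples include bounded-degree graphs that are vertex-transitive, or that are regular with $O(N^\alpha)$ cycles of each fixed length. So are the generators of group actions in which each nonidentity element has $O(N^\alpha)$ fixed points. Dense matrices are allowed.

**Theorem 1.** Let $\mathbf A_1,\dots,\mathbf A_d$ be homogeneous families, and let $\sigma_1,\dots,\sigma_d$ be independent uniform permutation matrices. Assume one of the following.

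- **(I)** The vector $\mathbf 1$ is an eigenvector of all the matrices and their adjoints. Put $\mathcal H=\mathbf 1^\perp$.
- **(II)** For all $i$ and $p$, $\ N^{-1}\langle\mathbf 1,p(\mathbf A_i)\mathbf 1\rangle-\operatorname{tr}p(\mathbf A_i)\to0$. Put $\mathcal H=\mathbb C^N$.

Let $\mathcal M_N$ be the reduced free product of $d$ copies of $(B(\mathcal H),\operatorname{tr})$, and let $\mathbf a_i$ be the copy of $\mathbf A_i|_{\mathcal H}$ in the $i$th factor. Then for every $*$-polynomial $P$ with matrix coefficients and every $\varepsilon>0$, whp
$$\big\|P(\sigma_1\mathbf A_1\sigma_1^{-1},\dots,\sigma_d\mathbf A_d\sigma_d^{-1})|_{\mathcal H}\big\|\le\|P(\mathbf a_1,\dots,\mathbf a_d)\|+\varepsilon .$$
If $P$ is self-adjoint, then whp the spectrum on the left lies within $\varepsilon$ of the spectrum on the right. The theorem is false if $\alpha=1/2$ is allowed.

A family *converges strongly* if the traces and norms of all its $*$-polynomials converge to those of a tuple in a $C^*$-algebra with a faithful trace.

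**Corollary 2.** If in addition each $\mathbf A_i|_{\mathcal H}$ converges strongly, then the conjugated families jointly converge strongly on $\mathcal H$, in probability, to free copies of their limits.

By conditioning, this also applies to independent permutation-invariant random families. Uniform permutations satisfy (I), which recovers Bordenave–Collins. Unitarily invariant families satisfy (II), which recovers Collins–Male in probability. As a new case, two strongly convergent group actions on $[N]$ with $O(N^\alpha)$ fixed points per nonidentity element yield a strongly convergent action of the free product.

For a regular graph $G$, let $\nu_G$ be its empirical eigenvalue distribution on $\mathbf 1^\perp$. Let $\mathsf b=\frac12(\delta_{-1}+\delta_1)$, and let $\boxplus$ denote free convolution.

**Corollary 3.** Let $G,G_1,\dots,G_d$ be homogeneous regular graphs of bounded degree, for instance vertex-transitive ones. For every $\varepsilon>0$, whp:

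1. The union of independent random relabellings of $G_1,\dots,G_d$ has all nontrivial eigenvalues within $\varepsilon$ of $\operatorname{supp}(\nu_{G_1}\boxplus\dots\boxplus\nu_{G_d})$.
2. Apart from $\deg G\pm1$, all eigenvalues of $G\star_\sigma G$ lie within $\varepsilon$ of $\operatorname{supp}(\nu_G\boxplus\mathsf b)$.

In a random twisted hypercube $\mathbf G_n$ we allow any coupling of the two halves at every level. Each new matching is independent of the two halves it joins.

**Corollary 4.** Let $A_{n,k}$ be the adjacency matrix of the last $k$ generations of edges of $\mathbf G_n$. For fixed $k\ge2$,
$$\|A_{n,k}-\mathbb EA_{n,k}\|\to2\sqrt{k-1}\quad\text{in probability.}$$
For $3\le k\le6$, also $\|A_{n,k}|_{\mathbf 1^\perp}\|\to2\sqrt{k-1}$ in probability.

The second assertion fails for $k\ge7$, because $k-2$ is an eigenvalue. Taking $k=3$ gives a spanning cubic almost-Ramanujan subgraph. This answers the first part of Question 8 of BDGZ. Its spectral gap certifies vertex expansion in polynomial time, which answers Question 6.

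A separate short argument answers their Question 7.

**Theorem 5.** Whp, the lazy walk on $\mathbf G_n$ has $t_{\rm mix}(\varepsilon)=\Theta(n\log(1/\varepsilon))$ for all $\varepsilon\le1/4$. This holds even if only the last matching is random.

### Method

We reveal the permutations one value at a time and eliminate the revealed coordinates by a Schur complement. What remains of the resolvent is nearly a martingale.

The argument draws on the resolvent updates of Batson–Spielman–Srivastava, the tree extensions of Bauerschmidt–Huang–Yau, the martingale characteristics of von Soosten–Warzel, and Lehner's norm formula. The reduction from polynomials to sums is Pisier's linearization argument. We do not obtain rates of convergence.

## 2. The gluing theorem

Matrices now have $r\times r$ blocks $B(x,y)$. We write $|\cdot|$ for the Frobenius norm and $\|\cdot\|$ for the operator norm. Inequalities between Hermitian matrices are in the semidefinite order.

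**Theorem 6.** Fix $d\ge2$, $r$, $K$, $\theta\in(0,1)$ and $\alpha<1/2$. For each $N$, let $R_i=I+B_i$ be Hermitian on $(\mathbb C^r)^N$ and let $w_i\in M_r$ be Hermitian. Suppose that for each $i\le d$:

- (a) $K^{-1}\le R_i\le K$ and $K^{-1}\le w_i\le K$;
- (b) $\sum_x|B_i(x,x)|^2=O(N^\alpha)$;
- (c) $N^{-1}\sum_{x,y}B_i(x,y)\to0$;
- (d) $\sum_{j\ne i}N^{-1}\sum_{x,y}B_j(x,y)w_jB_j(y,x)\le\theta w_i$.

Then for each $\varepsilon\in(0,1)$, whp $\ \sum_i\sigma_iR_i^{-1}\sigma_i^{-1}\ge d-1-\varepsilon$.

For orientation, let $M$ be a perfect matching and take $B_i=s(M-\mathbf 1\mathbf 1^*/N)$ with $0<s<1/\sqrt{d-1}$. The theorem then bounds a sum of $d$ random matchings on $\mathbf 1^\perp$ by $1/s+(d-1)s+o(1)$. Optimizing in $s$ gives Friedman's bound.

### The process

Let $U_1,\dots,U_d$ be disjoint copies of $[N]$, let $U$ be their union, and start with $B=\bigoplus B_i$. At stage $m=N,N-1,\dots$, each $U_i$ has $m$ elements. Reveal $x_i=\sigma_i^{-1}(m)\in U_i$. Given the past, the $x_i$ are independent and uniform. Put
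$$S=\{x_1,\dots,x_d\},\qquad U'=U\setminus S,\qquad E_{jk}=B(x_j,x_k).$$

Fix $0<\eta\le d^{-3}$ with $(d-1)(1-\eta)/(1+d\eta)\ge d-1-\varepsilon$. Call a block $E_{jk}$ *large* if $|E_{jk}|>\eta$. Call the step *regular* if at most one block with $j\le k$ is large. Define
$$\chi_i=1_{\{|E_{ii}|\le\eta\}},\qquad s_i=\sum_{(j,k)\ne(i,i)}|E_{jk}|,\qquad t_i=2\eta^{-2}\min(1,s_i).$$
Let $T$ have blocks $T_{ij}=\chi_i\chi_jI_r$ for $i\ne j$ and $T_{ii}=\chi_it_iI_r$. Let $L$ have blocks $L_{ij}=1_{i\ne j}I_r$. The matrix at the next stage is
$$B'=B_{U'U'}+B_{U'S}\,T\,B_{SU'}.$$

**Lemma 7.** Suppose that $I+B>0$ and the step is regular. Then $I+B'>0$. Moreover, if $f:U\to\mathbb C^r$ equals $\xi$ at every point of $S$, and $f'=f|_{U'}$, then
$$\langle f,(I+B)^{-1}f\rangle\ge(d-1-\varepsilon)|\xi|^2+\langle f',(I+B')^{-1}f'\rangle .$$

*Proof.* We first show that for $\beta\in(\mathbb C^r)^d$ and $u_j=\xi-\beta_j$,
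$$\langle u,(I+E)^{-1}u\rangle+\langle\beta,T\beta\rangle\ge(d-1-\varepsilon)|\xi|^2.\tag{1}$$

Suppose that no block is large, and put $\zeta=\xi-\sum_i\beta_i$. Then
$$|u|^2+\langle\beta,L\beta\rangle=(d-1)|\xi|^2+|\zeta|^2 .$$
Since $u_j=\zeta+\sum_{i\ne j}\beta_i$, Cauchy–Schwarz gives
$$\langle u,Eu\rangle\le d^3\eta|\zeta|^2+d\sum_is_i|\beta_i|^2\le|\zeta|^2+\sum_it_i|\beta_i|^2 .$$
Now (1) follows from $(I+E)^{-1}\ge I-E$.

Suppose that one block is large. We claim that
$$\langle u,(I+E)^{-1}u\rangle\ge(1+d\eta)^{-1}\sum_jp_j|u_j|^2,\qquad 0\le p_j\le\chi_j,\quad\sum_jp_j=d-1 .$$
If the large block is $E_{11}$, take $p=(0,1,\dots,1)$ and restrict to $k_1=0$ in the variational formula
$$\langle u,R^{-1}u\rangle=\sup_k\big(2\operatorname{Re}\langle k,u\rangle-\langle k,Rk\rangle\big).$$
If it is $E_{12}$, take $p=(\frac12,\frac12,1,\dots,1)$. Indeed, a positive $2\times2$ block matrix is at most twice its block diagonal, so $I+E\le(1+d\eta)\operatorname{diag}(2,2,1,\dots,1)$.

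In both cases $t_j\ge2/\eta$ whenever $\chi_j=1$. Hence $\langle\beta,T\beta\rangle\ge\eta^{-1}\sum_j\chi_j|\beta_j|^2$. Together with $|u_j|^2\ge(1-\eta)|\xi|^2-\eta^{-1}|\beta_j|^2$, this proves (1).

Now apply the variational formula to $I+B$, with test vector $(k,h)$ on $S\cup U'$. Optimize in $k$ and use (1) with $\beta=B_{SU'}h$. For every $h$ this gives
$$\langle f,(I+B)^{-1}f\rangle\ge(d-1-\varepsilon)|\xi|^2+2\operatorname{Re}\langle h,f'\rangle-\langle h,(I+B')h\rangle .$$
Taking $\xi=0$ and $f'$ a small positive multiple of $h$ shows that $I+B'>0$. Optimizing in $h$ finishes the proof. ∎

Given $\xi\in(\mathbb C^r)^N$, set $f(x)=\xi(\sigma_i(x))$ on $U_i$. At the first stage, $\langle f,(I+B)^{-1}f\rangle$ is the quadratic form in Theorem 6. Each value of $\xi$ occurs $d$ times in $f$, and $d/(1+1/d)\ge d-1$. Iterating Lemma 7 therefore reduces Theorem 6 to the following statement.

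> **(★)** Whp there is a stage at which $\|B\|\le1/d$ and all previous steps were regular.

## 3. One-step estimates

Let $W$ be block diagonal, equal to $w_i$ on $U_i$. Let $Z$ be the $U\times[d]$ block matrix with $Z(x,i)=1_{x\in U_i}I_r$, and put $v=BZ$. Write $\operatorname{Tr}_iF=\sum_{x\in U_i}F(x,x)\in M_r$. We track
$$\Phi_i=\frac{\operatorname{Tr}_i(BWB)}m,\qquad\mu=\frac{Z^*BZ}m,\qquad V=\frac{|v|^2}m,$$
$$D=\sum_x|B(x,x)|^2,\qquad Q_s=\frac1m\sum_j|\lambda_j(B)|^s .$$

Fix $\vartheta=(1+\theta)/2$ and $\gamma$ with $\max(\alpha,1/4)<\gamma<1/2$. Put $\Lambda=m^{1/100}$. Primes denote the next stage, and $\mathbb E$ is conditional on the current stage. Constants $C$ depend only on the fixed parameters.

**Lemma 8.** Suppose that $m\ge2$ and
$$B\ge-I,\quad\|B\|\le\Lambda,\quad D\le m^\gamma,\quad|\mu|\le\frac1{4d},\quad\sum_{j\ne i}\Phi_j\le\vartheta w_i\ \text{ for all }i.\tag{2}$$
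Then:

1. $\mathbb E\Phi_i'\le\big(1-\frac{1-\vartheta}m\big)\Phi_i+Cm^{-6/5}$, and $|\Phi_i'-\Phi_i|\le C\Lambda^4/m$.
2. $\mathbb E|\mu'|^2\le|\mu|^2+Cm^{-6/5}$.
3. $\mathbb EV'\le\big(1-\frac1{2m}+\frac{CQ_2}m\big)V+\frac{CQ_2}m+Cm^{-6/5}$.
4. $\mathbb EQ_q'\le\big(1+\frac Cm(\sqrt V+\sqrt{Q_2}+m^{-1/5})\big)Q_q$ for $q\in\{2,200\}$.
5. $\mathbb ED'\le\big(1-\frac2{3m}+\frac{CQ_4}m\big)D+C\Lambda^4/m$.
6. The step is irregular with probability at most $Cm^{2\gamma-2}$.

*Proof.* By (2), $Q_2\asymp\sum_i\operatorname{Tr}\Phi_i\le C$ and $V\le C\Lambda^2$.

Let $e_j$ be the inclusion of $\mathbb C^r$ at $x_j$, and put
$$e=(e_1,\dots,e_d),\qquad c=Be=(c_1,\dots,c_d),\qquad\pi=ee^*,\qquad X=cTc^*.$$
Padding with zeros, we have $B'=(I-\pi)(B+X)(I-\pi)$ and $Z'=Z-e$. Also
$$\mathbb Ee=Z/m,\qquad\mathbb E\pi=I/m,\qquad|T|\le C,\qquad|T-L|\le C|E|.$$

For a fixed matrix $F$ and $j\ne k$,
$$\mathbb E\big[|F(x_j,x_k)|^2\mid x_j\big]\le r\|F\|^2/m.\tag{3}$$
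Since $s_i$ omits $E_{ii}$, it follows that
$$\mathbb E|E|^2+\mathbb E[t_i^2\mid x_i]\le C(D+\Lambda^2)/m\le Cm^{-1/2}.\tag{4}$$

Let $\hat Z$ be $Z$ with the rows satisfying $|B(x,x)|>\eta$ set to zero, so that $|Z-\hat Z|\le Cm^{1/4}$. By independence and (4),
$$\mathbb E[eTe^*]=m^{-2}\hat ZL\hat Z^*+\Theta,\qquad0\le\Theta\le Cm^{-3/2}\sqrt{D+\Lambda^2},\tag{5}$$
where $\Theta$ is diagonal. In particular,
$$\big\|\mathbb E[eTe^*]-m^{-2}ZLZ^*\big\|\le Cm^{-5/4}.\tag{6}$$
For fixed matrices $F,G$ with block rows $F(x),G(x)$, independence and (4) also give
$$\mathbb E|F^*eTe^*G|^2\le\frac C{m^2}\Big(|F|^2|G|^2+(D+\Lambda^2)\sum_x|F(x)|^2|G(x)|^2\Big).\tag{7}$$

**Part 1.** Put $Y=cLc^*-ec^*-ce^*$. Both $Y$ and $B'-B$ have bounded rank and norm $O(\Lambda^2)$. Their difference has norm $O(\Lambda^2|E|)$. Since $|\operatorname{Tr}_iF|\le C\operatorname{rank}(F)\|F\|$, we obtain the increment bound and
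$$(m-1)\Phi_i'=m\Phi_i+\operatorname{Tr}_i(YWB+BWY+YWY)+O(\Lambda^4|E|).$$
As $\mathbb EY=m^{-2}vLv^*-2B/m$, the terms linear in $Y$ have total mean $-4\Phi_i+O(\Lambda^3/m)$.

The matrix $Y=Y^*$ is a sum of terms $\pm fg^*$, where $(f,g)$ is $(e_j,c_j)$, $(c_j,e_j)$, or $(c_j,c_k)$ with $j\ne k$. Thus each entry of $\operatorname{Tr}_i(YWY^*)$ is a sum of terms
$$\pm\operatorname{Tr}\big[(\tilde f^*Mf)(g^*W\tilde g)\big],$$
where $M$ is a fixed block-diagonal contraction. Each factor is $O(\Lambda^2)$. By (3) and (4), a factor involving two different members of the list $e_1,\dots,e_d,c_1,\dots,c_d$ has expected norm $O(m^{-1/4})$.

So, up to $O(\Lambda^2m^{-1/4})$, only the terms with $(\tilde f,\tilde g)=(f,g)$ contribute. The three types have respective total means
$$\Phi_i,\qquad\Phi_i,\qquad\sum_j\mathbb E\operatorname{Tr}_i\Big(c_j\Big(\sum_{k\ne j}\Phi_k\Big)c_j^*\Big)\le\vartheta\Phi_i .$$
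Here we used $\mathbb E\,c_k^*Wc_k=\Phi_k$ and the independence of $x_j$ and $x_k$. Therefore $(m-1)\mathbb E\Phi_i'\le(m-2+\vartheta)\Phi_i+Cm^{-1/5}$.

**Part 2.** Put $y=e^*v$, so that $\mathbb Ey=\mu$ and $\mathbb E|y|^2=V$. Expanding $(Z-e)^*(B+X)(Z-e)$ gives
$$(m-1)(\mu'-\mu)=\mu-y-y^*+E+(y-E)^*T(y-E).$$
By (4) and (6), the right side has mean $-\mu+\mu L\mu+O(m^{-1/5})$. By (7) with $F=G=v$, its second moment is $O(\Lambda^4m^{1/2})$. Expand $|\mu'|^2$ and use $|\mu L\mu|\le|\mu|$.

**Part 3.** We have $v'=(I-\pi)(v+u)$ with $u=-c+cT(y-E)$. By (4) and (6),
$$\operatorname{Re}\mathbb E\langle v,u\rangle=-V+m^{-1}\operatorname{Re}\operatorname{Tr}(v^*vL\mu)+O(\Lambda^3m^{-1/4})\le-\tfrac34V+Cm^{-1/5}.$$
For the term containing $E$ we used $\mathbb E|c^*v|^2\le\Lambda^2V$. By (7) with $F=B$ and $G=v$,
$$\mathbb E|u|^2\le CQ_2(1+V)+C\Lambda^4m^{-1/2}.$$
Now use $(m-1)V'\le|v+u|^2$.

**Part 4.** Put $k=q/2-1$ and $\Xi=|B^kX|^2+|X|^q$. We first prove that
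$$\mathbb E\,\Xi\le C(Q_2+m^{-2/5})Q_q.\tag{8}$$
For the first term of $\Xi$, apply (7) with $F=B^{q/2}$ and $G=B$.

For the second term, define the measure $\nu_x$ by $\int f\,d\nu_x=\operatorname{Tr}f(B)(x,x)$. Since $B\ge-I$, we have $|\lambda|\le\lambda+2$ on its support. Thus $\int|\lambda|\,d\nu_x\le3r$ whenever $|B(x,x)|\le\eta$. For such $x$ and $s\ge1$, Hölder's inequality gives
$$\Big(\int\lambda^2d\nu_x\Big)^s\le(3r)^{s-1}\int|\lambda|^{s+1}d\nu_x .$$
Hence $\mathbb E[\chi_i|c_i|^{2s}]\le CQ_{s+1}$ for $1\le s\le q$. By independence, (4) and Cauchy–Schwarz,
$$\mathbb E|X|^q\le CQ_{q/2+1}^2+Cm^{-1/2}Q_{q+1}\le C(Q_2+\Lambda m^{-1/2})Q_q .$$
This proves (8).

The sequence $j\mapsto|B^jX|$ is log-convex, so $|B^jX|\le\Xi^{(j+1)/q}$ for $0\le j\le k$. Let $B_s=B+sX$ with $0\le s\le1$. Expanding $B_s^kX$ into products of factors $B^jX$ shows that $|B_s^kX|^2\le C\Xi$. The weighted AM–GM inequality in an eigenbasis of $B_s$ gives
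$$|B_s^jXB_s^{k-j}|\le|B_s^kX|,\qquad|\operatorname{Tr}(B_s^jXB_s^{2k-j}X)|\le|B_s^kX|^2 .$$
Taylor's formula therefore yields
$$|(B+X)^{q/2}-B^{q/2}|\le C\sqrt\Xi,\qquad\operatorname{Tr}(B+X)^q\le\operatorname{Tr}B^q+q\operatorname{Tr}(B^{q-1}X)+C\Xi .$$
By Jensen's inequality in an eigenbasis of $B'$,
$$\begin{aligned}\operatorname{Tr}B'^q&\le\operatorname{Tr}(B+X)^q-|(B+X)^{q/2}e|^2\\&\le mQ_q-|B^{q/2}e|^2+q\operatorname{Tr}(B^{q-1}X)+C\Xi+C|B^{q/2}e|\sqrt\Xi .\end{aligned}$$
Here $\mathbb E|B^{q/2}e|^2=Q_q$. By (6) and $\|B\|^q\le mQ_q$,
$$\mathbb E\operatorname{Tr}(B^{q-1}X)\le Cm^{-2}|Z^*B^qv|+Cm^{-1/4}Q_{q+1}\le C(\sqrt V+m^{-1/5})Q_q .$$
Combining these estimates with (8) proves Part 4.

**Part 5.** Write $\Delta_x=B(x,x)$ and $X_x=X(x,x)$. Using $|\Delta_x/2+2X_x|^2\ge0$ for $x\in S$, we get
$$D'\le D-\tfrac34\sum_{x\in S}|\Delta_x|^2+2\sum_{x\in U}\langle\Delta_x,X_x\rangle+4\sum_{x\in U}|X_x|^2 .$$
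The first sum has mean $D/m$. Apply (7) with $F=G$ equal to each block column of $B$. This bounds the mean of the last sum by $C(D+\Lambda^2)Q_4/m$.

By (5), $|\mathbb EX|\le\frac Cm\big(\Lambda^2+\sqrt{(D+\Lambda^2)Q_4}\big)$. The cross term has mean at most
$$2\sqrt D\,|\mathbb EX|\le\frac D{12m}+12m|\mathbb EX|^2 .$$
Since $Q_4\le C\Lambda^2$, Part 5 follows.

**Part 6.** Any two distinct blocks with $j\le k$ can be ordered so that the second involves an index absent from the first. By (3) and Markov's inequality, the first is large with probability $O(m^{\gamma-1})$. The same bound holds for the second, conditionally on the points of the first. ∎

## 4. Proof of Theorem 6

Fix $\rho>0$. Put $\kappa=\frac12\min(1-\vartheta,\frac15)$ and
$$\varphi_m=(m/N)^\kappa+m^{-\kappa}.$$
Then $\varphi_{m-1}\ge(1-2\kappa/m)\varphi_m$. For each $s>0$, the sum $\sum_{m\le N}\varphi_m^s/m$ is bounded uniformly in $N$.

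We will choose large constants $K_1,K_2,K_3,m_0$ in this order, with $m_0\ge K_3$. Stop the process at stage $m_0$, after an irregular step, or as soon as one of these conditions fails:
$$Q_2\le K_1\varphi_m,\qquad V\le K_2\sqrt{\varphi_m},\qquad Q_{200}\le K_3,$$
$$D\le m^\gamma,\qquad|\mu|\le\frac1{4d},\qquad\sum_{j\ne i}\Phi_j\le\vartheta w_i\ \text{ for all }i.$$
By (a)–(d), they hold initially for large $N$. Before stopping, $I+B>0$ by Lemma 7, and $\|B\|\le(K_3m)^{1/200}\le\Lambda$. Thus Lemma 8 applies.

We use the supermartingale maximal inequality in the following form. Suppose $Y\ge0$ satisfies $\mathbb EY'\le(1+a_m)Y+b_m$ before stopping, with deterministic $a_m,b_m\ge0$. Then, up to and including the stopping stage,
$$\mathbb P(\max Y>A)\le e^{\sum a_m}\Big(Y_{\rm start}+\sum b_m\Big)\Big/A.\tag{9}$$
We make each of the seven reasons for stopping early have probability at most $\rho$.

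1. Apply (9) to $\sum_i\operatorname{Tr}\Phi_i/\varphi_m$, with $a_m=0$ and $b_m=Cm^{-11/10}$. This fixes $K_1$.
2. Apply it to $V/\sqrt{\varphi_m}$, with $a_m=CK_1\varphi_m/m$ and $b_m=CK_1\sqrt{\varphi_m}/m+Cm^{-11/10}$. This fixes $K_2$.
3. Apply it to $Q_{200}$. Here $b_m=0$, and $\sum a_m$ is bounded in terms of $K_1$ and $K_2$. This fixes $K_3$.
4. Apply it to $D/m^\gamma$, which starts at $o(1)$. Since $Q_4\le\sqrt{Q_2Q_6}$, the sum $\sum a_m$ is bounded in terms of $K_1$ and $K_3$. Also $\sum b_m\le Cm_0^{-1/5}$, so a large $m_0$ suffices.
5. Apply it to $|\mu|^2$, which starts at $o(1)$ and has $\sum b_m\le Cm_0^{-1/5}$.
6. The accumulated drift of $\Phi_i$ is at most $Cm_0^{-1/5}I$. Its martingale part has second moment at most $C\sum_{m>m_0}m^{-1.92}$. The last condition initially holds with margin $(\vartheta-\theta)/K$, so Doob's inequality suffices for large $m_0$.
7. An irregular step occurs with probability at most $C\sum_{m>m_0}m^{2\gamma-2}$. This is small for large $m_0$, because $\gamma<1/2$.

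So for large $N$, the process reaches $m_0$ without any failure with probability at least $1-7\rho$.

At stage $\lfloor\sqrt N\rfloor$, an unstopped process has $Q_2\le K_1\varphi_{\lfloor\sqrt N\rfloor}=o(1)$. Apply (9) to $Q_2$ from that stage, using Part 4 of Lemma 8, which has no additive error. Since $m_0$ is fixed, outside a further event of probability $o(1)$ we have $\|B\|^2\le m_0Q_2\le d^{-2}$ at stage $m_0$. As $\rho$ was arbitrary, (★) holds. ∎

## 5. Proof of Theorem 1

We may assume $d\ge2$.

### Sums

Let $p_i$ be self-adjoint $*$-polynomials with coefficients in $M_r$. Put $h_i=p_i(\mathbf a_i)$ and $h=\sum h_i$. We claim that whp
$$\lambda_{\max}\Big(\sum_i\sigma_ip_i(\mathbf A_i)\sigma_i^{-1}\Big|_{\mathcal H}\Big)\le\max\operatorname{spec}h+2\varepsilon.\tag{10}$$

Let $\mathsf E_i$ be the trace-preserving conditional expectation onto $M_r\otimes(i\text{th factor})$, and $\mathsf E$ the one onto $M_r$. Put $G=(z-h)^{-1}$ and $g=\mathsf EG$.

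We use operator-valued subordination and the additivity of the $R$-transform (Voiculescu, IMRN 2000; see also Belinschi–Mai–Speicher, Crelle 2017). They state that for large real $z$ there are $\omega_i(z)\in M_r$ with
$$\mathsf E_iG=(\omega_i-h_i)^{-1},\qquad\sum_i\omega_i=z+(d-1)g^{-1}.\tag{11}$$
The function $h_i+(\mathsf E_iG)^{-1}$ is analytic for $z>\max\operatorname{spec}h$, so (11) extends to that whole interval.

Take $z=\max\operatorname{spec}h+\varepsilon$, and let dots denote derivatives in $z$. The positive operators $g$, $\mathsf E_iG$ and
$$\dot\omega_i=(\mathsf E_iG)^{-1}\mathsf E_i(G^2)(\mathsf E_iG)^{-1}$$
are bounded above and away from zero, uniformly in $N$. Define
$$b_i=g^{-1/2}(\mathsf E_iG)g^{-1/2}-1,\qquad w_i=g^{1/2}\dot\omega_ig^{1/2},\qquad\Gamma=-g^{-1/2}\dot gg^{-1/2}.$$
Then $\mathsf Eb_i=0$. Differentiating $g=\mathsf E(\omega_i-h_i)^{-1}$ and the second identity of (11) gives
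$$\Gamma=w_i+\mathsf E(b_iw_ib_i),\qquad\sum_iw_i=g+(d-1)\Gamma .$$
Consequently, for some $\theta<1$ independent of $N$,
$$\sum_{j\ne i}\mathsf E(b_jw_jb_j)=w_i-g\le\theta w_i.\tag{12}$$

View $b_i$ as a matrix on $\mathbb C^r\otimes\mathcal H$. In case (I), extend it by zero on $\mathbb C^r\otimes\mathbf 1$. Call the result $\tilde B_i$. Its diagonal blocks average to zero.

By polynomial approximation of $1/x$, on $\mathbb C^r\otimes\mathcal H$ the matrix $\tilde B_i$ is approximated to any fixed accuracy by polynomials in $\mathbf A_i$ with bounded degree and coefficients. A bounded operator supported on $\mathbb C^r\otimes\mathbf 1$ has blocks $O(1/N)$. So by homogeneity, for each $\delta>0$ only $O(N^\alpha)$ diagonal blocks of $\tilde B_i$ have norm above $\delta$. Condition (c) holds exactly in case (I), and by the same approximation in case (II).

Fix $\alpha'\in(\max(\alpha,0),1/2)$. Choose $\delta_N\to0$ so slowly that at most $N^{\alpha'}$ diagonal blocks have norm above $\delta_N$. Set the other diagonal blocks to zero. The resulting $B_i$ satisfy $\|B_i-\tilde B_i\|\to0$. By (12) they satisfy (a)–(d), with a slightly larger $\theta<1$.

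By (11), on $\mathbb C^r\otimes\mathcal H$,
$$\sum_i\sigma_i(I+\tilde B_i)^{-1}\sigma_i^{-1}-(d-1)=g^{1/2}\Big(z-\sum_i\sigma_ip_i(\mathbf A_i)\sigma_i^{-1}\Big)g^{1/2}.$$
By Theorem 6, the left side is at least $-o(1)$ in probability. This proves (10).

### General polynomials

Given any subsequence, pass to a further one along which $\|P(\mathbf a)\|$ converges. By a diagonal argument, we may also assume that almost surely (10) holds eventually for every $r$, every rational $\varepsilon$, and all $p_i$ with rational complex coefficients. By density, it then holds for all coefficients. Fix such an outcome.

Regard the $\mathbf a_i$ as elements of $\prod\mathcal M_N/\bigoplus\mathcal M_N$. Regard the conjugated families as elements of $\prod B(\mathcal H)/\bigoplus B(\mathcal H)$, faithfully represented on a Hilbert space. By (10), the map
$$\sum_ip_i(\mathbf a_i)\longmapsto\sum_ip_i(\sigma_i\mathbf A_i\sigma_i^{-1})$$
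is well defined, unital and completely positive on the operator system of such sums.

Arveson's theorem extends it to a unital completely positive map $\psi$ on the $C^*$-algebra generated by the $\mathbf a_i$. Each generator $a$ satisfies $\psi(a^*a)=\psi(a)^*\psi(a)$ and $\psi(aa^*)=\psi(a)\psi(a)^*$. By Choi's multiplicative domain theorem, $\psi$ is a $*$-homomorphism. It is therefore completely contractive, which proves the norm bound.

For the spectral inclusion, pass to a subsequence along which $\operatorname{spec}P(\mathbf a)$ converges in Hausdorff distance to a set $\Sigma$. Choose a polynomial $f$ with $|f|\le1/3$ near $\Sigma$, and $f\ge1$ at distance at least $\varepsilon/2$ from $\Sigma$ within a fixed interval containing all the spectra. Then apply the norm bound to $f(P)$. ∎

Sharpness of the exponent is proved in the next section.

## 6. Corollaries and sharpness

We use two published results.

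- **(F1)** Strong convergence is preserved by reduced free products (Skoufranis; Pisier, *Strong convergence for reduced free products*, 2016).
- **(F2)** Take independent, uniformly bounded, permutation-invariant families. An alternating product of polynomials in the individual families, each with its diagonal subtracted, has normalized trace tending to zero in probability (Au–Cébron–Dahlqvist–Gabriel–Male, 2021).

**Proof of Corollary 2.** Theorem 1 and (F1) give the upper bounds on norms. By homogeneity, the diagonals in (F2) are asymptotically scalar in normalized Frobenius norm. Hence the joint moments converge to the free ones. Faithfulness of the limiting trace gives the lower bounds. ∎

**Sharpness.** Let $A_1=A_2$ be a permutation with $\lceil\sqrt N\rceil$ fixed points and one further cycle. It satisfies the homogeneity condition with $\alpha=1/2$, and converges strongly to a Haar unitary. By (F1) and Kesten's formula, the free norm of $\sum_i(a_i+a_i^*)$ tends to $2\sqrt3$. However, with probability tending to $1-1/e$, the two conjugates share a fixed point. The corresponding sum then has eigenvalue $4$ on $\mathbf 1^\perp$.

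**Proof of Corollary 3.** Part 1 is immediate from Theorem 1.

For Part 2, write the matching as $\sigma_0^{-1}\sigma_1$ and conjugate by $\operatorname{diag}(\sigma_0,\sigma_1)$. The twist of matrices $A_0,A_1$ becomes
$$\begin{pmatrix}\sigma_0A_0\sigma_0^{-1}&I\\I&\sigma_1A_1\sigma_1^{-1}\end{pmatrix},\qquad\text{with free model}\qquad\begin{pmatrix}a_0&0\\0&a_1\end{pmatrix}+\begin{pmatrix}0&1\\1&0\end{pmatrix}.\tag{13}$$
If $a_0,a_1$ are free with a common law $\nu$, the two summands are free. Indeed, the nonzero entries of their centered alternating products are centered alternating products in $a_0$ and $a_1$. The free model thus has law $\nu\boxplus\mathsf b$. The functions constant on each half give the eigenvalues $\deg G\pm1$. ∎

**Proof of Corollary 4.** The graph of $A_{n,k}$ is a twist of two graphs, each distributed as that of $A_{n-1,k-1}$.

Condition on these halves. A cycle of fixed length using $s\ge1$ matching edges can be chosen in $O(N^s)$ ways, and is present with probability $O(N^{-s})$. By induction on $k$, the expected number of cycles of each fixed length is bounded.

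By Borel–Cantelli, $A_{n,k}$ is almost surely homogeneous. Its empirical law tends to the Kesten–McKay law $\mathsf b^{\boxplus k}$, whose support is $[-2\sqrt{k-1},2\sqrt{k-1}]$. The same holds for $A_{n,k}-\mathbb EA_{n,k}$, because $\mathbb EA_{n,k}$ has entries $O(1/N)$. This gives the lower bounds. It also shows that the asserted upper bounds are equivalent to strong convergence on $\mathbf 1^\perp$.

For $k=2$, the upper bounds are the triangle inequality. For the induction step, pass to a subsequence along which both halves converge strongly almost surely. Condition on the halves and apply Corollary 2 to (13). This gives the bound $2\sqrt{k-1}+o(1)$ on $\mathbf 1^\perp\oplus\mathbf 1^\perp$.

On functions constant on each half, the centered matrix vanishes and the uncentered one has eigenvalues $k$ and $k-2$. Finally, $k-2\le2\sqrt{k-1}$ for $k\le6$. ∎

## 7. Proof of Theorem 5

Fix the two halves, each with $N=2^{n-1}$ vertices.

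Every twisted hypercube, with Laplacian $\mathcal L$ and uniform probability measure, satisfies
$$\operatorname{Ent}(f^2)\le\langle f,\mathcal Lf\rangle .$$
This follows by induction. By the entropy chain rule and the two-point log-Sobolev inequality, the term added at a twist is at most
$$\tfrac12(\|f_0\|_2-\|f_1\|_2)^2\le\tfrac12\|f_0-f_1\circ\sigma\|_2^2,$$
and the right side is the Dirichlet form of the new matching.

Gross's theorem then gives $\|e^{-\mathcal L}f\|_2\le\|f\|_{1+e^{-4}}$. From now on let $\mathcal L$ be the Laplacian of the two disjoint halves. Applying this inequality to a point mass in either half yields
$$e^{-2\mathcal L}(x,x)\le N^{-1+2e^{-4}}\le N^{-0.9}.$$

Let $M$ be the last matching. The lazy walk is
$$\mathcal P=\Big(1-\frac1{2n}\Big)\mathcal Q+\frac M{2n},\qquad\mathcal Q=I-\frac{\mathcal L}{2n-1}.$$
The doubly stochastic matrix $\mathcal K=\mathcal Q^{4n}$ satisfies $0\le\mathcal K\le e^{-2\mathcal L}$. Hence its entries are at most $N^{-0.9}$.

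For $x$ in the first half and $y$ in the second,
$$(\mathcal KM\mathcal K)(x,y)=\sum_z\mathcal K(x,z)\mathcal K(\sigma z,y).$$
This has mean $1/N$, and changes by at most $2N^{-1.8}$ under a transposition of $\sigma$. By Azuma's inequality, it is below $1/(2N)$ with probability at most $\exp(-cN^{0.6})$. So whp all entries between opposite halves are at least $1/(2N)$. Multiplication by $\mathcal Q$ on either side preserves this property.

In the expansion of $\mathcal P^{9n}$, keep the $n$ terms that have exactly one factor $M$ and at least $4n$ factors $\mathcal Q$ on each side of it. Their total weight is bounded below. Hence $\mathcal P^{9n}(x,y)\ge c/N$ for $x,y$ in opposite halves.

The walk also stays in its own half for $9n$ steps with probability bounded below. Therefore $\mathcal P^{18n}(x,y)\ge c'/N$ for all $x,y$. Doeblin's argument gives $t_{\rm mix}(\varepsilon)=O(n\log(1/\varepsilon))$.

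Conversely, the function equal to $\pm1$ on the two halves has eigenvalue $1-1/n$. The total variation distance at time $t$ is therefore at least $\frac12(1-1/n)^t$, which gives the matching lower bound. ∎
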